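\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\ot}{\otimes}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\io}{\iota}
\newcommand{\BB}{\mathbb B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\g}{\mathfrak g}
\newcommand{\bt}{\mathbf t}
\newcommand{\wD}{\widetilde D}
\newcommand{\hD}{\widehat\Delta}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
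\newcommand{\spec}{\operatorname{sp}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\ess}{\mathrm{ess}}
\newcommand{\DN}{\mathrm{DN}}
\newcommand{\TN}{\mathrm{TN}}

\begin{document}

\title[The spectral metric structure of $G_q$]{The spectral metric structure of $q$-deformed compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every simply connected compact semisimple Lie group $G$ and every $q\in(0,1]$, we construct a Dirac operator on the Drinfeld--Jimbo deformation $G_q$ which turns $C(G_q)$ into a compact quantum metric space. No twisted commutators are involved: the operator defines a regular spectral triple, is equivariant under left translations, has the spectrum of the classical Dirac operator and represents the fundamental class in $K$-homology. As $q$ tends to $1$, these spectral triples converge to the Riemannian spin geometry of $G$ in Latr\'emoli\`ere's spectral propinquity. The operators are obtained from those of Neshveyev and Tuset by a rotation at high energies, built from Poisson transforms of almost central functions on the quantum flag manifold.
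\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A compact Lie group comes with a group law, a Dirac operator and a geodesic distance. Each of these has an operator algebraic counterpart: the compact quantum groups of Woronowicz \cite{Wor}, the spectral triples of Connes \cite{Con94} and the compact quantum metric spaces of Rieffel \cite{Rie98,Rie04}. The basic test of whether the three theories fit together is provided by the Drinfeld--Jimbo deformations $G_q$ of a simply connected compact semisimple Lie group $G$. One would like an equivariant spectral triple $(C(G_q),H,D)$, with the classical spectrum and index theory, for which Connes' distance
\begin{equation}\label{eq:connes}
d(\mu,\nu)=\sup\{|\mu(x)-\nu(x)| : \|[D,x]\|\leq 1\}
\end{equation}
metrises the weak$^*$ topology on the state space. One would also like this geometry to approach that of $G$ as $q$ tends to $1$.

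To our knowledge, these requirements have so far only been met separately. Equivariant spectral triples on $SU_q(2)$ were found in \cite{CP,DLSSV}, and Neshveyev and Tuset constructed an isospectral Dirac operator $D_q$ on every $G_q$ and computed its $K$-homology class \cite{NT10,NT11}. These papers do not consider the distance \eqref{eq:connes}. On the metric side, there are quantum metrics on $C(SU_q(2))$ coming from its description as an extension \cite{Cha}, including ones given by spectral triples \cite{HZ}, but equivariance and a classical limit are not part of those results. Length functions give quantum metrics through iterated commutators \cite{BVZ}; see also \cite{AuKy}. Among homogeneous spaces, \eqref{eq:connes} is known to metrise the weak$^*$ topology for the Podle\'s sphere \cite{AgKa} and the quantum projective spaces \cite{MiKa}, and the Podle\'s spheres converge to the round sphere \cite{AKK}.

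The work closest to ours is that of Kaad and Kyed \cite{KK}, extended to quantum spheres in \cite{Kaa}. They obtain equivariant quantum metrics on $SU_q(2)$ which converge to the round metric. Their Dirac operators have only twisted commutators bounded, and do not form spectral triples for $q<1$. They point out that none of the Dirac operators previously proposed for $SU_q(2)$ was known to give a compact quantum metric space, and suggest that twists cannot be avoided. Our first result shows that all the requirements can be met without twists, for every $G$.

\begin{theoremletter}[see Theorem \ref{t:main}]\label{t:A}
Let $S$ be the spinor module of $G$. For every $q\in(0,1]$ there is a selfadjoint operator $\wD_q$ on $L^2(G_q)\ot S$, with $\wD_1$ the Dirac operator of $G$, such that the following hold:
\begin{enumerate}
\item $(\cO(G_q),L^2(G_q)\ot S,\wD_q)$ is a regular spectral triple of the same parity as $\dim G$.
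\item $\wD_q$ is equivariant for the action of $G_q$ by left translations.
\item $\wD_q$ is unitarily equivalent to the Dirac operator of $G$.
\item The $K$-homology class of $\wD_q$ corresponds to that of the Dirac operator of $G$ under the canonical $KK$-equivalence between $C(G_q)$ and $C(G)$.
\item The seminorm $x\mapsto\|[\wD_q,x]\|$, on its maximal domain, turns $C(G_q)$ into a compact quantum metric space.
\end{enumerate}
\end{theoremletter}

We take $\wD_q=w_qD_qw_q^*$, where $w_q$ is an equivariant unitary and $w_q-1$ is compact. Properties (2)--(4) are then inherited from $D_q$, and the task is to achieve (5) while keeping the commutators bounded. For $q<1$ the quantum flag manifold contains a copy of the compact operators, and with it many almost central elements. We show that the inner derivations given by these elements control the distance from any state to the counit. Izumi's Poisson transform \cite{Izu} converts the elements into equivariant operators, and it does not shrink the derivations, even modulo compact operators. Each of countably many derivations may therefore be given its own far-out interval of the spectrum, where it is inserted into $D_q$ by a small rotation. The use of large multiples of almost central elements is in the spirit of the work of Christensen and Ivan on AF algebras \cite{CI}.

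Since our seminorms satisfy the Leibniz inequality, we can study the classical limit in Latr\'emoli\`ere's propinquity \cite{Lat16}, as suggested in \cite{KK}. We can also use the spectral propinquity \cite{Lat22}, which takes the Dirac operator into account and vanishes only between unitarily equivalent spectral triples.

\begin{theoremletter}[see Theorem \ref{t:limit}]\label{t:B}
The operators in Theorem \ref{t:A} can be chosen such that $(C(G_q),L^2(G_q)\ot S,\wD_q)$ converges to the canonical spectral triple of $G$ in the spectral propinquity as $q$ tends to $1$. Moreover, the compact quantum metric spaces converge to $G$ with its geodesic distance in the quantum Gromov--Hausdorff propinquity, and hence in Rieffel's quantum Gromov--Hausdorff distance.
\end{theoremletter}

Both theorems appear to be new already for $SU_q(2)$. The main difficulty in Theorem \ref{t:B} is to bound the commutators by the exact Lipschitz constant, uniformly at all energies. For this we write the commutators of $D_q$ as integrals along the Knizhnik--Zamolodchikov connection, and then average $D_q$ over a random walk on the dual of $G_q$.

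Let us also say what is not claimed. The unitaries $w_q$ depend on choices, and we assert nothing about the distance defined by $D_q$ itself, nor about equivariance under right translations. The choices are made for each $q$ separately. Thus we prove continuity at $q=1$ but not at points $q<1$, where the twisted family of \cite{KK} is continuous as well.

Section \ref{s:cqms} contains a general convergence criterion and Section \ref{s:prelim} the background on $G_q$. In Section \ref{s:dirac} we establish the properties of $D_q$ that we need. Theorem \ref{t:A} is proved in Section \ref{s:metric} and Theorem \ref{t:B} in Section \ref{s:limit}.

\subsection{Notation and standing assumptions}
We fix a non-trivial simply connected compact semisimple Lie group $G$, with Lie algebra $\g$ and maximal torus $T$. The invariant inner product on $\g$ is the one used to define $G_q$ in \cite{NT11}, and $\Lip$ denotes the Lipschitz constant for the resulting geodesic distance. The irreducible representation of highest weight $\la$ is $V_\la$, and $\rho$ is half the sum of the positive roots. We write $\tr$ for the normalised trace, $\spec$ for the spectrum and $\|\cdot\|_{\ess}$ for the norm modulo compact operators. When $\dim G$ is even, the words \emph{even} and \emph{odd} refer to the grading of $S$; otherwise they impose no condition. The counit is $\epsilon$, while $\ep$ is a positive number.

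\section{Compact quantum metric spaces}\label{s:cqms}

In this section we recall the metric notions and prove a criterion for the convergence of spectral triples which share their Dirac operator.

\subsection{Definitions}
Let $L\colon A\to[0,\infty]$ be a densely defined $*$-invariant seminorm on a unital $C^*$-algebra, with $L(1)=0$. For states $\mu,\nu$ put $d_L(\mu,\nu)=\sup\{|\mu(a)-\nu(a)| : L(a)\leq1\}$. It suffices to take the supremum over selfadjoint $a$. The pair $(A,L)$ is a \emph{compact quantum metric space} if $d_L$ metrises the weak$^*$ topology. By \cite[Theorem 1.8]{Rie98}, this happens if and only if the selfadjoint part of the unit ball of $L$ is totally bounded modulo scalars.

For a selfadjoint operator $D$ we put $L_D(a)=\|[D,a]\|$ if $a$ preserves the domain of $D$ and the commutator is bounded, and $L_D(a)=\infty$ otherwise. This seminorm is lower semicontinuous and satisfies the Leibniz inequality. A spectral triple $(A,H,D)$ is \emph{metric} if $(A,L_D)$ is a compact quantum metric space. For the Dirac operator of $G$ we have $L_D=\Lip$ on real functions \cite[Chapter 6]{Con94}.

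\subsection{A convergence criterion}
Let $(A,H,D)$ and $(B,H,D)$ be metric spectral triples, and let $\omega\in\BB(H)$ be a positive contraction with $\omega p=p$ for some projection $p\neq0$. By the definition in \cite{Lat16}, the quantum propinquity between $(A,L_D)$ and $(B,L_D)$ is at most $r$ provided that:
\begin{enumerate}
\item[(a)] for each selfadjoint $a\in A$ with $L_D(a)\leq1$ there is a selfadjoint $b\in B$ with $L_D(b)\leq1$ and $\|a\omega-\omega b\|\leq r$, and vice versa;
\item[(b)] each state of $A$, and each state of $B$, is within distance $r$ of the restriction of a state of $\BB(H)$ supported on $p$.
\end{enumerate}
Rieffel's distance is then at most $2r$. The spectral propinquity is defined in terms of the extent and the separation of metrical tunnels; we use the formulation in \cite[Section 1]{Lat26}. The choice of a finite rank $\omega$ below follows Latr\'emoli\`ere's treatment of quantum tori \cite{Lat15}.

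\begin{prop}\label{p:criterion}
Let $(A_q,H,D)$, $q\in(0,1]$, be metric spectral triples, let $h_q$ be a state on $A_q$, and put $\cB_q=\{a=a^*\in A_q : L_D(a)\leq1,\ h_q(a)=0\}$. Suppose that for every $\ep>0$ there are finitely many families $(z_q)_q$ of selfadjoint elements $z_q\in A_q$ such that
\begin{enumerate}
\item for $q=1$ and all $q$ close to $1$, the elements $z_q$ lie in $\cB_q$ and are $\ep$-dense there;
\item $z_q\to z_1$ strongly and $\max\spec z_q\to\max\spec z_1$ as $q\to1$.
\end{enumerate}
Then $(A_q,H,D)\to(A_1,H,D)$ in both the quantum and the spectral propinquity.
\end{prop}
\begin{proof}
Fix $\ep\in(0,1)$ and the corresponding families. Choose $f\in C_c^\infty(\mathbb R,[0,1])$ equal to $1$ on $[-1,1]$, and put $\omega=f(D/R)$ and $p=1_{[-R,R]}(D)$. Writing $f$ as a Fourier integral gives $\|[\omega,a]\|\leq CL_D(a)/R$. We may therefore take $R$ so large that
\[
\|[\omega,a]\|\leq\ep L_D(a),\qquad \|(1-\omega)\zeta\|\leq\ep\|D\zeta\|,\qquad \max\spec(pz_1p)\geq\max\spec z_1-\ep
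\]
for all $a$, $\zeta$ and $z_1$, where $pz_1p$ acts on $pH$. As $\omega$ has finite rank, for $q$ close to $1$ we also have $\|(z_q-z_1)\omega\|\leq\ep$ and $\max\spec z_q\leq\max\spec z_1+\ep$. Hence (a) holds with $r=3\ep$, and $\max\spec a\leq\max\spec(pap)+5\ep$ for all $a\in\cB_q\cup\cB_1$. The sets $\cB_q$ and $\cB_1$ are compact, convex and symmetric, so the minimax theorem gives (b) with $r=5\ep$. This proves the first claim. We also see that $\cB_q$ and $\cB_1$ are bounded in norm by $\Lambda=2+\sup_{b\in\cB_1}\|b\|$.

Equip $A_q\oplus A_1$ with the Leibniz seminorm
\[
L(a,b)=\max\{L_D(a),\ L_D(b),\ (5\ep)^{-1}\|a\omega-\omega b\|\}.
\]
For a state $\phi$ supported on $p$ we have $|\phi(a)-\phi(b)|\leq5\ep L(a,b)$. Together with (a) and (b), this shows that $L$ defines a tunnel of extent at most $10\ep$. It also shows that $\|a-b\|\leq4\Lambda+5$ when $a,b$ are selfadjoint and $L(a,b)\leq1$. Put $\DN(\zeta)=\|\zeta\|+\|D\zeta\|$ and $\ep'=(4\Lambda+11)\ep$. Splitting $\zeta$ as $\omega\zeta+(1-\omega)\zeta$, we obtain for selfadjoint $a,b$ that
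\begin{equation}\label{eq:modular}
\|(a-b)\zeta\|\leq\ep'L(a,b)\DN(\zeta).
\end{equation}
Now regard $H\oplus H$ as a Hilbert module over $\mathbb C^2$, give $\mathbb C^2$ the seminorm $|s-s'|/\ep'$, and put
\[
\TN(\zeta,\zeta')=\max\{\DN(\zeta),\ \DN(\zeta'),\ \|\zeta-\zeta'\|/\ep'\}.
\]
This norm dominates the module norm and has compact unit ball. Its two quotients equal $\DN$, since $\TN(\zeta,\zeta)=\DN(\zeta)$. The inner Leibniz inequality follows from
\[
|\langle\zeta,\eta\rangle-\langle\zeta',\eta'\rangle|\leq2\ep'\,\TN(\zeta,\zeta')\TN(\eta,\eta'),
\]
and \eqref{eq:modular} gives the modular one, $\TN(a\zeta,b\zeta')\leq(\|(a,b)\|+L(a,b))\TN(\zeta,\zeta')$. We thus have a metrical tunnel of extent at most $\ep'$. Finally, $|\langle\eta,e^{isD}\zeta\rangle-\langle\eta,e^{isD}\zeta'\rangle|\leq\ep'\DN(\eta)\TN(\zeta,\zeta')$ for all $s\in\mathbb R$, so the separation of the two unitary groups is at most $\ep'$. Hence the spectral propinquity is at most $\ep'$.
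\end{proof}

\section{Preliminaries on $G_q$}\label{s:prelim}

We describe all the quantum groups $G_q$ on one vector space and one Hilbert space, following \cite{NT11}. General facts about compact quantum groups may be found in \cite{NT13}.

\subsection{The continuous field}
Let $\cU=\prod_\la\BB(V_\la)$, with the coproduct $\hD$ of the group $G$. Let $(e_k)$ be an orthonormal basis of $\g$, put $\bt=-\sum_ke_k\ot e_k$, and write $q=e^{\pi i\hbar}$ with $\hbar\in i\mathbb R$. On a tensor product of three representations, the equation
\begin{equation}\label{eq:KZ}
\Psi'(s)=\hbar\Big(\frac{\bt_{12}}{s}+\frac{\bt_{23}}{s-1}\Big)\Psi(s),\qquad 0<s<1,
\end{equation}
has unitary solutions $\Psi_0,\Psi_1$ with $\Psi_0(s)s^{-\hbar\bt_{12}}\to1$ as $s\to0$ and $\Psi_1(s)(1-s)^{-\hbar\bt_{23}}\to1$ as $s\to1$. Drinfeld's associator $\Phi$ is defined by $\Psi_0=\Psi_1\Phi$.

By the Kazhdan--Lusztig theorem, in the form \cite[Section 2]{NT11}, the completed quantised enveloping algebra can be identified with the $*$-algebra $\cU$ in such a way that its coproduct is $\hD_q=\cF_q\hD(\cdot)\cF_q^*$. Here $\cF_q\in\prod_{\la,\mu}\BB(V_\la\ot V_\mu)$ is a unitary whose components are continuous in $q$, we have $\cF_1=1$, and
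\begin{equation}\label{eq:twist}
(\io\ot\hD)(\cF_q)^*(1\ot\cF_q)^*(\cF_q\ot1)(\hD\ot\io)(\cF_q)=\Phi .
\end{equation}
Dually, all the Hopf $*$-algebras $\cO(G_q)$ have the same underlying coalgebra $\cO=\bigoplus_\la\BB(V_\la)^*$. We refer to the summands as \emph{Peter--Weyl components}. The coproduct $\Delta$, the counit $\epsilon$, the Haar functional $h$ and the corepresentation matrices $u^V\in\BB(V)\ot\cO$ do not depend on $q$, and neither do the fusion rules. The product and the involution depend continuously on $q$. We write $x_q$ for $x\in\cO$ regarded as an element of $C(G_q)$, and omit the subscript when $q$ is fixed. The sections $q\mapsto x_q$ define a continuous field of $C^*$-algebras \cite[Theorem 1.2 and Remark 1.3]{NT11}. Since $G_q$ is coamenable, $h$ is faithful and $\epsilon$ is bounded on $C(G_q)$.

We fix a faithful self-conjugate representation $U$ of $G$ which contains the trivial representation, and put $u=u^U$. The coefficient spaces $\cO_m$ of $U^{\ot m}$ increase and exhaust $\cO$.

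\subsection{Equivariant operators}
The formula $X\mapsto(\io\ot X)\Delta$ defines a $*$-representation of $\cU$ on $\cO\subseteq L^2(G_q)$. By \cite[Lemmas 3.1 and 3.2]{NT11}, we may identify $L^2(G_q)$ with $L^2(G)$ in such a way that this representation is independent of $q$ and $q\mapsto x_q$ is strongly continuous for every $x\in\cO$.

Put $H=L^2(G)\ot S$. An \emph{equivariant operator} is an element $X=(X_\la)$ of $\cU\ot\BB(S)$. It acts as $1\ot X_\la$ on the finite dimensional summand $\overline{V_\la}\ot V_\la\ot S$ of $H$, and we identify it with its closure. For such an operator, $1\ot X$ commutes with the multiplicative unitary $W(a\ot b)=\Delta(b)(a\ot1)$, which satisfies $\Delta(x)=W(1\ot x)W^*$. This is the meaning of equivariance under left translations, as in \cite{KK}.

Let $N$ be the central equivariant operator with $N_\la=|\la+\rho|$. We write $p_I=1_I(N)$ and $p_R=p_{[0,R]}$. For a finite dimensional representation $V$, the definition of the product in $\cO(G_q)$ gives
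\begin{equation}\label{eq:nabla}
[X,u^V]=u^V\,\nabla_VX,\qquad\text{where}\quad\nabla_VX=(\hD_q\ot\io)(X)-1\ot X
\end{equation}
and the first leg acts on $V$. Let $r_V$ be the largest length of a weight of $V$. If $V_\nu\subseteq V\ot V_\la$, then $|N_\nu-N_\la|\leq r_V$. So the $\la$-component of $\nabla_VX$ depends only on the $X_\nu$ with $|N_\nu-N_\la|\leq r_V$, and
\begin{equation}\label{eq:cutoff}
\|[f(N),u^V]\|\leq r_V\Lip(f)
\end{equation}
for Lipschitz functions $f$. If $V\subseteq U^{\ot m}$, the Leibniz rule gives $\|[X,u^V]\|\leq m\|[X,u]\|$. Hence each $x\in\cO$ admits a constant $C_x$, independent of $q$ and $X$, such that
\begin{equation}\label{eq:generator}
\|[X,x_q]\|\leq C_x\|[X,u]\| .
\end{equation}

\subsection{The Berezin transforms}
The character $\Tr u$ is selfadjoint, so that
\[
\kappa:=\dim U-\Tr u=\frac12\sum_{i,j}(u_{ij}-\delta_{ij})^*(u_{ij}-\delta_{ij})=\frac12\sum_{i,j}(u_{ij}-\delta_{ij})(u_{ij}-\delta_{ij})^* .
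\]
Consequently, states $\chi$ converge weak$^*$ to $\epsilon$ whenever $\chi(\kappa)\to0$. Define the unit vectors
\[
\xi_m=\frac{(\Tr u)^m}{h((\Tr u)^{2m})^{1/2}}=\sum_\mu a_{m,\mu}\Tr u^{V_\mu}\in\cO_m
\]
and the states $\chi_m(x)=h(\xi_mx\xi_m)$ on $C(G_q)$. Irreducible characters are orthonormal for every $q$, and the numbers $a_{m,\mu}\geq0$ and $\kappa_m:=\chi_m(\kappa)>0$ depend only on the fusion rules. For $q=1$ the measures $\xi_m^2\,dg$ concentrate at the identity. It follows that $\kappa_m\to0$ and $a_{m,\mu}\to0$ as $m\to\infty$. Thus, for every $q$, we have $\chi_m\to\epsilon$ weak$^*$ and $\xi_m\to0$ weakly in $L^2(G_q)$.

The right and left \emph{Berezin transforms}
\[
\beta_m=(\io\ot\chi_m)\Delta\qquad\text{and}\qquad\beta_m'=(\chi_m\ot\io)\Delta
\]
are unital completely positive maps $C(G_q)\to\cO_{2m}$ which converge pointwise to the identity. They preserve each Peter--Weyl component, and there they depend continuously on $q$.

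For a selfadjoint equivariant operator $X$ and $x\in C(G_q)$, put $L_{X,R}(x)=\|[p_RX,p_Rxp_R]\|$. Since the union of the spaces $p_RH$ is a core for $X$, we have $L_X=\sup_RL_{X,R}$. The following slicing argument goes back to \cite{Li}; see also \cite{AKK,KK}.

\begin{lemma}\label{l:slice}
Let $L$ be $L_X$ or $L_{X,R}$. Then $L(\beta_m'x)\leq L(x)$ for all $x\in C(G_q)$, and $\|x-\beta_mx\|\leq d_L(\chi_m,\epsilon)$ whenever $L(x)\leq1$.
\end{lemma}
\begin{proof}
Let $\phi=\langle\zeta,\cdot\,\zeta'\rangle$ for unit vectors $\zeta,\zeta'\in L^2(G_q)$, and put $y=(\phi\ot\io)\Delta(x)$. By equivariance,
\[
[p_RX,p_Ryp_R]=(\phi\ot\io)\big(W(1\ot[p_RX,p_Rxp_R])W^*\big),
\]
so $L(y)\leq L(x)$. Taking $\phi=\chi_m$ gives the first claim. The second follows from $\phi(\beta_mx-x)=(\chi_m-\epsilon)(y)$ by taking the supremum over $\phi$.
\end{proof}

\begin{prop}\label{p:lipnorm}
Let $X$ be a selfadjoint equivariant operator with $[X,u]$ bounded. Suppose that $|\chi(x)-\epsilon(x)|\leq C\chi(\kappa)^{1/2}L_X(x)$ for all states $\chi$ and all $x\in\cO$. Then $d_{L_X}(\chi,\epsilon)\leq C\chi(\kappa)^{1/2}$ for all states $\chi$, and $(C(G_q),L_X)$ is a compact quantum metric space.
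\end{prop}
\begin{proof}
If $L_X(x)\leq1$, apply the hypothesis to $\beta_m'x$ and let $m\to\infty$. This gives the estimate. In particular, the selfadjoint $x$ with $L_X(x)\leq1$ and $\epsilon(x)=0$ form a bounded set. By Lemma \ref{l:slice}, this set is within $C\kappa_m^{1/2}$ of a bounded subset of the finite dimensional space $\cO_{2m}$, for every $m$. It is therefore totally bounded.
\end{proof}

\section{Spectral geometry on $G_q$}\label{s:dirac}

In this section we recall the operator of Neshveyev and Tuset, sharpen their bound on its commutators, and describe the effect of conjugating it by an equivariant unitary.

\subsection{The Dirac operator of Neshveyev and Tuset}
Let $S$ be an irreducible module over the Clifford algebra of $\g$, with generators $\gamma_k=\gamma(e_k)$ satisfying $\gamma_k^2=-1$. The Lie algebra acts on $S$ by $\widetilde{\operatorname{ad}}(e)=\frac14\sum_k\gamma_k\gamma([e,e_k])$, and as a representation of $G$ the space $S$ is a multiple of $V_\rho$. Put
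\[
\Sigma=\sum_ke_k\ot\gamma_k\qquad\text{and}\qquad\Omega=\frac16\sum_k\gamma_k\,\widetilde{\operatorname{ad}}(e_k)\in\BB(S).
\]
Both are selfadjoint, odd and $G$-invariant. The Dirac operator of $G$ is $D_1=\Sigma+3\Omega$, and Kostant's formula \cite{Kos} states that $(\Sigma+2\Omega)^2=N^2$. The operator of \cite{NT10} is $D_q=\cF_qD_1\cF_q^*$, where the second leg of $\cF_q$ acts on $S$. Thus
\[
D_q=NF_q+\Omega,
\]
where $F_q=N^{-1}\cF_q(\Sigma+2\Omega)\cF_q^*$ is an odd selfadjoint unitary which commutes with the action of $G_q$ on each $V_\la\ot S$. By \cite{NT11}, the $K$-homology class of $D_q$ corresponds to that of $D_1$ under the canonical $KK$-equivalence.

It is shown in \cite{NT10}, using \eqref{eq:KZ}, that $D_q$ has bounded commutators with $\cO(G_q)$. We need a version of their estimate with the correct leading term.

\begin{lemma}\label{l:sharp}
For all $q\in(0,1]$ and all dominant $\mu$ we have $\|[D_q,u^{V_\mu}]\|\leq|\mu|+C_0$, where $C_0=|\rho|+2\|\Omega\|$.
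\end{lemma}
\begin{proof}
We work on $V_\mu\ot V_\la\ot S$ and put $X(s)=1\ot D_1+(1-s)\Sigma_{13}$. Then $X(0)=(\hD\ot\io)(D_1)$ commutes with $\bt_{12}$. The operator $X(1)=1\ot D_1$ commutes with $(\io\ot\hD)(\cF_q)$ by invariance, and also with $\bt_{23}$, since the Casimir element is scalar on $V_\la$ and on $S$. By \eqref{eq:twist}, the unitary $(\cF_q\ot1)(\hD\ot\io)(\cF_q)$ therefore conjugates $X(0)-\Phi^*X(1)\Phi$ into $\nabla_{V_\mu}D_q$.

Writing $X(s)=X(0)-s\Sigma_{13}=X(1)+(1-s)\Sigma_{13}$, we find
\[
\Big[\frac{\bt_{12}}{s}+\frac{\bt_{23}}{s-1},X(s)\Big]=-[\bt_{12}+\bt_{23},\Sigma_{13}]=0,
\]
where the last equality holds because $\Sigma$ is invariant. Hence the derivative of $\Psi_0^*X\Psi_0$ is $-\Psi_0^*\Sigma_{13}\Psi_0$. The limits of $\Psi_0^*X\Psi_0$ at $0$ and $1$ are $X(0)$ and $\Phi^*X(1)\Phi$, so
\[
X(0)-\Phi^*X(1)\Phi=\int_0^1\Psi_0(s)^*\,\Sigma_{13}\,\Psi_0(s)\,ds .
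\]
On $V_\mu\ot S$ we have $\|\Sigma\|\leq N_\mu+2\|\Omega\|$, and the lemma follows from \eqref{eq:nabla}.
\end{proof}

\subsection{Rotations}
We fix $q$ and write $D=D_q$ and $F=F_q$. For $x\in\cO$ the operator $N[F,x]=[D,x]-[N,x]F$ is bounded, so $[F,x]$ is compact. Conjugating $D$ by a unitary close to $1$ adds, to first order, a commutator with $F$:

\begin{lemma}\label{l:rotate}
There is a constant $C_1\geq1$, depending only on $G$, such that for every selfadjoint equivariant operator $K$,
\[
e^{iK/N}De^{-iK/N}=D+i[K,F]+Q\qquad\text{with}\qquad\|Q_\la\|\leq C_1\frac{\|K_\la\|+\|K_\la\|^2}{N_\la}.
\]
\end{lemma}
\begin{proof}
The first order term in Taylor's formula is $i[K,F]+i[K,\Omega]/N$. The remainder is at most $2\|K_\la\|^2N_\la^{-2}\|D_\la\|$, and $\|D_\la\|\leq(1+\|\Omega\|/|\rho|)N_\la$.
\end{proof}

The next lemma shows that little is lost in passing from $K$ to $[K,F]$, provided that we may multiply by a matrix acting on $S$. Put $c_q=(\dim_qS)^{-3}$, where $\dim_q$ denotes the quantum dimension.

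\begin{lemma}\label{l:spinor}
Let $X\in\cU$ be bounded and let $x\in\cO$. There is an even selfadjoint unitary $Y\in\BB(S)$ such that
\[
\big\|\big[[X\ot Y,F],x\big]\big\|_{\ess}\geq\tfrac12c_q\|[X,x]\|_{\ess}.
\]
\end{lemma}
\begin{proof}
Let $\mathcal Y$ be the finite group generated by the products $\gamma_k\gamma_l$. Each of its elements is a scalar multiple of an even selfadjoint unitary. Let $\overline F$ be the average of $YFY^*$ over $\mathcal Y$. We claim that $\|\overline F\|_{\ess}\leq1-c_q$.

If $\dim G$ is even, then $\mathcal Y$ contains the product of all the $\gamma_k$, which anticommutes with $F$, so $\overline F=0$. If $\dim G$ is odd, then $\mathcal Y$ acts irreducibly and $\overline F=(\io\ot\tr)(F)\ot1$. The normalised trace of $N_\la F_\la$ is $2\tr\Omega$. So for large $\la$, both spectral projections $f_\pm$ of $F_\la$ are non-zero. They project onto subrepresentations of $V_\la\ot S$. If $V_\nu\subseteq V_\la\ot S$, then $V_\la\subseteq V_\nu\ot\overline S$, and hence $\dim_qV_\nu\geq\dim_qV_\la/\dim_qS$. The normalised right quantum trace $\tau$ on $\BB(S)$ therefore satisfies
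\[
(\io\ot\tau)(f_\pm)=\frac{\dim_q(\operatorname{Ran}f_\pm)}{\dim_qV_\la\,\dim_qS}\cdot1\geq(\dim_qS)^{-2}.
\]
Since $\tau$ is a state, $\tau\leq\Tr\leq\dim_qS\cdot\tr$. Thus $(\io\ot\tr)(f_\pm)\geq c_q$, which proves the claim.

Now pass to the Calkin algebra, where $F$ commutes with $x$. With $Z=[X,x]\ot1$ we have $[[X\ot Y,F],x]=[ZY,F]$. Let $a$ be the maximum of $\|[ZY,F]\|$ over $\mathcal Y$. From $Z[Y,F]=[ZY,F]-[Z,F]Y$ we get $\|Z(YFY^*-F)\|\leq2a$, and hence $\|Z(F-\overline F)\|\leq2a$. By the claim, $F-\overline F$ has an inverse of norm at most $1/c_q$. So $\|Z\|\leq2a/c_q$.
\end{proof}

\section{Quantum metrics on $G_q$}\label{s:metric}

Throughout this section we fix $q\in(0,1)$. We first show that inner derivations control the distance to the counit. We then reproduce these derivations by equivariant operators, and finally insert them into $D_q$.

\subsection{Inner derivations}
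Each $t\in T$ defines a character $\ev_t$ of $C(G_q)$. The quantum flag manifold is given by
\[
C(T\backslash G_q)=\{y\in C(G_q) : (\ev_t\ot\io)\Delta(y)=y\text{ for all }t\in T\}.
\]
We use two facts, which rest on the work of Soibelman \cite{Soi} and of Stokman and Dijkhuizen \cite{SD}.
\begin{enumerate}
\item[(F1)] $C(T\backslash G_q)$ is the closed span of the elements $(u^{V_\la}_{1i})^*u^{V_\la}_{1j}$. Here we use orthonormal weight bases whose first vector has highest weight.
\item[(F2)] There is a representation $\pi$ of $C(G_q)$ on a Hilbert space $H_0$ such that $\pi(C(T\backslash G_q))$ contains the compact operators, the representations $\pi_t=(\ev_t\ot\pi)\Delta$, $t\in T$, form a faithful family, and $\epsilon$ factors through each $\pi_t$.
\end{enumerate}
For $G_q/T$ in place of $T\backslash G_q$, these are contained in \cite[Corollary 2.4 and Theorem 3.1]{NT12}, with $\pi$ the representation attached to the longest element of the Weyl group, except for the assertion about $\epsilon$. That assertion holds because $\pi$ is a tensor product of representations attached to simple roots. Modulo compact operators, each factor yields the characters $\ev_s$ for all $s$ in the corresponding circle, and these circles generate $T$. One passes to $T\backslash G_q$ by composing with the unitary antipode and transposing.

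For $x\in C(G_q)$ put
\[
M(x)=\sup\big\{\|[y,x]\| : y=y^*\in C(T\backslash G_q),\ \|[y,u]\|\leq1\big\}.
\]

\begin{prop}\label{p:inner}
For all states $\chi$ and all $x$ with $M(x)<\infty$, we have
\[
|\chi(x)-\epsilon(x)|\leq3\chi(\kappa)^{1/2}M(x).
\]
\end{prop}
\begin{proof}
The states satisfying the inequality form a weak$^*$ closed convex set. By (F2), it thus suffices to treat $\chi=\langle\zeta,\pi_t(\cdot)\zeta\rangle$ for a unit vector $\zeta$. Let $\chi'=\langle\zeta',\pi_t(\cdot)\zeta'\rangle$ be another such state, and choose $y\in C(T\backslash G_q)$ with $\pi(y)=|\zeta\rangle\langle\zeta'|$. For $s\in T$ we have $\pi_s(y)=\pi(y)$ and $\pi_s(u)=(\ev_s(u)\ot1)\pi(u)$. So $\|\pi_s([y,u])\|$ is independent of $s$, and by faithfulness
\[
\|[y,u]\|=\|[\pi(y),\pi_t(u)-1]\|\leq(2\chi(\kappa))^{1/2}+(2\chi'(\kappa))^{1/2}.
\]
Since $u$ is unitary, the same bound holds for $y^*$, and hence for the real and imaginary parts of $y$. Therefore
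\[
|\chi'(x)-\chi(x)|=|\langle\zeta,\pi_t([y,x])\zeta'\rangle|\leq2\sqrt2\,\big(\chi(\kappa)^{1/2}+\chi'(\kappa)^{1/2}\big)M(x).
\]
As $\epsilon$ factors through $\pi_t$, we have $0\in\spec\pi_t(\kappa)$. We may thus vary $\zeta'$ so that $\chi'(\kappa)\to0$, and then $\chi'\to\epsilon$.
\end{proof}

\subsection{The Poisson transform}
Izumi's Poisson transform \cite{Izu} is the unital completely positive map $\Theta$ from $C(G_q)$ to the bounded elements of $\cU$ given on a representation $V$ by
\[
\Theta(y)_V=(\io\ot h)\big(u^{V*}(1\ot y)u^V\big).
\]
It identifies the quantum flag manifold with the Poisson boundary of the dual of $G_q$ \cite{INT,Tom}. The following proposition is closely related to that theorem, but we give a direct proof.

\begin{prop}\label{p:poisson}
For $y\in C(T\backslash G_q)$ and $x\in C(G_q)$ we have
\[
\|[\Theta(y),u]\|\leq\|[y,u]\|\qquad\text{and}\qquad\|[\Theta(y),x]\|_{\ess}\geq\|[y,x]\| .
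\]
\end{prop}
\begin{proof}
From \eqref{eq:nabla} and $u^{V\ot V'}=u^V_{13}u^{V'}_{23}$ we get, for all $y\in C(G_q)$,
\begin{equation}\label{eq:theta}
u^{V*}(1\ot\Theta(y))u^V=(\io\ot\Theta)\big(u^{V*}(1\ot y)u^V\big).
\end{equation}
The first inequality follows, since $\Theta$ is completely contractive.

Let $\omega$ be a weak$^*$ cluster point of the vector states $\langle\xi_m,\cdot\,\xi_m\rangle$ on $\BB(L^2(G_q))$. It vanishes on the compact operators and restricts to $\epsilon$, so $C(G_q)$ lies in its multiplicative domain. We claim that $\phi=\omega\circ\Theta$ agrees with $\epsilon$ on $C(T\backslash G_q)$. Write $v=u^{V_\la}$ in a basis as in (F1). Applying $\omega$ to \eqref{eq:theta} gives
\begin{equation}\label{eq:invariant}
\sum_k\phi(v_{ki}^*\,y\,v_{kj})=\delta_{ij}\phi(y),\qquad y\in C(G_q).
\end{equation}
Unitarity of the conjugate corepresentation means that $\sum_i\varrho_iv_{ki}^*v_{li}=\varrho_k\delta_{kl}$. Here $\varrho_i=q^{\pm2(\rho,\mu_i)}$, where $\mu_i$ is the weight of the $i$th basis vector and the sign is fixed by convention. Put $s_j=\phi(v_{1j}^*v_{1j})$. Inserting $y=\varrho_iv_{1i}v_{1j}^*$ in \eqref{eq:invariant} and summing over $i$ gives $\varrho_1s_j=\varrho_j\phi(v_{1j}v_{1j}^*)$. Hence
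\[
\sum_j\frac{\varrho_1}{\varrho_j}s_j=\sum_j\phi(v_{1j}v_{1j}^*)=1=\sum_j\frac{\varrho_j}{\varrho_1}s_j .
\]
The numbers $\varrho_1/\varrho_j-\varrho_j/\varrho_1$ with $j\neq1$ are non-zero and have the same sign. So $s_j=0$ for $j\neq1$, and $s_1=1$. The claim now follows from (F1) and the Cauchy--Schwarz inequality.

Let $\mathbb V=\bigoplus_\la u^{V_\la}$, with the first leg acting on $L^2(G_q)$. This is the right regular corepresentation, a unitary multiplier of $\mathbb K(L^2(G_q))\ot_{\min}C(G_q)$, and
\[
\mathbb V(x\ot1)\mathbb V^*=\Delta(x),\qquad\mathbb V(\Theta(y)\ot1)\mathbb V^*=(\Theta\ot\io)\Delta(y).
\]
The second formula is obtained by applying $\io\ot h\ot\io$ to $(\io\ot\Delta)(u^{V*}(1\ot y)u^V)$. We may therefore define a unital completely positive map
\[
\mathcal E(Z)=(\omega\ot\io)\big(\mathbb V(Z\ot1)\mathbb V^*\big)\in C(G_q)
\]
on the $C^*$-algebra generated by $C(G_q)$, the image of $\Theta$ and the compact operators. It kills the compact operators and fixes $C(G_q)$, so it is a $C(G_q)$-bimodule map. For $y\in C(T\backslash G_q)$ we have $\Delta(y)\in C(T\backslash G_q)\ot_{\min}C(G_q)$, and the claim gives $\mathcal E(\Theta(y))=(\phi\ot\io)\Delta(y)=y$. Thus $\mathcal E([\Theta(y),x])=[y,x]$, which proves the second inequality.
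\end{proof}

\subsection{$G_q$ as a compact quantum metric space}
We can now construct the rotation. For Theorem \ref{t:A} one may take $K_0=0$ below; the general case is needed for the classical limit.

\begin{prop}\label{p:construct}
Let $\eta,R>0$, let $K_0$ be a bounded even selfadjoint equivariant operator, and put $D^0=D+i[K_0,F]$. There is an even selfadjoint equivariant operator $K$, with $p_RK=p_RK_0$ and $\|K_\la\|/N_\la\to0$, such that $\wD=e^{iK/N}De^{-iK/N}$ satisfies
\begin{enumerate}
\item $\|[\wD-D^0,u]\|\leq4\eta+2C_1\sup_\la\big(\|K_{0,\la}\|+\|K_{0,\la}\|^2\big)/N_\la$;
\item $L_{\wD}(x)\geq\frac12c_q\,\eta\,M(x)$ for all $x\in\cO$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose a countable subset of $\cO$ which meets each $\cO_m$ in a dense set, and a countable dense subset of $\{y=y^*\in C(T\backslash G_q) : \|[y,u]\|\leq1\}$. Let $(x_n,y_n)_{n\geq1}$ list the pairs from these two sets, each pair occurring infinitely often. Put $b_n=\frac12c_q\eta\|[y_n,x_n]\|$.

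By Lemma \ref{l:spinor} and Proposition \ref{p:poisson}, there is an even selfadjoint unitary $Y_n$ such that $K_n=\pm\eta\,\Theta(y_n)\ot Y_n$ satisfies $\|[K_n,u]\|\leq\eta$ and $\|[[K_n,F],x_n]\|_{\ess}\geq b_n$. By the triangle inequality, we may choose the sign such that
\begin{equation}\label{eq:sign}
\big\|\big[D^0+i[K_n,F],x_n\big]\big\|_{\ess}\geq b_n .
\end{equation}

We recursively choose intervals $I_n=[R_n,R_n']$. Let $f_n$ be the piecewise affine function which equals $1$ on $I_n$ and vanishes at distance $R_n/2$ or more from $I_n$. With $a_n=\|K_0\|+\|K_n\|$, we require that
\begin{enumerate}
\item[(i)] the support of $f_n$ lies to the right of $R$, and more than $2r_U$ to the right of the preceding supports;
\item[(ii)] $2C_1(a_n+a_n^2)/R_n\leq\min\{\eta/2,1/n\}$;
\item[(iii)] $\|[f_n(N)[K_n,F],u]\|\leq3\eta$;
\item[(iv)] $\|p_{I_n}[D^0+i[K_n,F],x_n]p_{I_n}\|\geq b_n-1/n$.
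\end{enumerate}
The first three conditions hold for all large $R_n$, whatever $R_n'$ is. For (iii), note that the commutator equals
\[
[f_n(N),u][K_n,F]+f_n(N)[[K_n,u],F]+f_n(N)[K_n,[F,u]].
\]
The middle term has norm at most $2\eta$. The other two tend to zero as $R_n\to\infty$, by \eqref{eq:cutoff} and by the compactness of $[F,u]$. Once $R_n$ is fixed, \eqref{eq:sign} gives (iv) for all large $R_n'$.

Put $K=K_0+\sum_nf_n(N)K_n$. Then $p_RK=p_RK_0$ by (i), and $\|K_\la\|/N_\la\to0$ by (ii). Lemma \ref{l:rotate} gives
\[
\wD=D^0+i\sum_nf_n(N)[K_n,F]+Q,
\]
where $\|Q_\la\|\leq\min\{\eta/2,1/n\}$ if $N_\la$ is in the support of $f_n$, and $\|Q_\la\|\leq C_1(\|K_{0,\la}\|+\|K_{0,\la}\|^2)/N_\la$ if it is in none of the supports. By (i), at most one term of the sum contributes to each component of $\nabla_U$ of the sum. So the commutator of the sum with $u$ has norm at most $3\eta$. Together with $\|[Q,u]\|\leq2\|Q\|$, this proves (1). In particular $L_{\wD}$ is finite on $\cO$, and hence continuous on each $\cO_m$.

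On $p_{I_n}H$ the operator $\wD$ is within $1/n$ of $D^0+i[K_n,F]$. So (iv) gives
\[
L_{\wD}(x_n)\geq\|p_{I_n}[\wD,x_n]p_{I_n}\|\geq b_n-(1+2\|x_n\|)/n .
\]
Letting $n\to\infty$ along the occurrences of a fixed pair $(x,y)$, we obtain $L_{\wD}(x)\geq\frac12c_q\eta\|[y,x]\|$. By density, (2) follows.
\end{proof}

\begin{theorem}\label{t:main}
Every operator $\wD$ given by Proposition \ref{p:construct} has the properties (1)--(5) of Theorem \ref{t:A}. Moreover, for all states $\chi$ on $C(G_q)$,
\begin{equation}\label{eq:distance}
d_{L_{\wD}}(\chi,\epsilon)\leq\frac{6}{c_q\,\eta}\,\chi(\kappa)^{1/2}.
\end{equation}
\end{theorem}
\begin{proof}
The unitary $w=e^{iK/N}$ is even and equivariant, and $\wD=(w\cF_q)D_1(w\cF_q)^*$. This gives (2) and (3), as well as the parity and the compactness of the resolvent. The commutators with $\cO$ are bounded by Proposition \ref{p:construct}(1), Lemma \ref{l:sharp} and \eqref{eq:generator}.

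For regularity, consider the span of the operators $xZ$, with $x\in\cO$ and $Z$ bounded and equivariant. By \eqref{eq:nabla}, it is an algebra which contains $[\wD,\cO]$ and is stable under $[N,\cdot\,]$. The spectrum of $\wD_\la$ lies within $\|\Omega\|$ of $\{\pm N_\la\}$, so $|\wD|-N$ belongs to this algebra. The algebra is therefore stable under $[|\wD|,\cdot\,]$, and (1) follows.

Since $w-1$ is compact, the bounded transforms of $\wD$ and $D_q$ differ by a compact operator, which gives (4). Finally, Propositions \ref{p:inner} and \ref{p:construct}(2) verify the hypothesis of Proposition \ref{p:lipnorm}, and this gives (5) and \eqref{eq:distance}.
\end{proof}

\section{The classical limit}\label{s:limit}

It remains to choose the data $K_0$, $R$ and $\eta$ as functions of $q$. We proceed in three steps:
\begin{enumerate}
\item[1.] We choose $K_0$ and $R$ such that the commutators of $D^0$ are asymptotically bounded by the Lipschitz constant.
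\item[2.] We let $\eta$ tend to zero so slowly that the Berezin transforms approximate the identity uniformly in $q$.
\item[3.] We apply Proposition \ref{p:criterion}.
\end{enumerate}
Throughout, $q\geq1/2$, and an element of $\cO$ is called \emph{real} if it is real valued on $G$.

\subsection{Averaging the Dirac operator}
Write $u^\mu=u^{V_\mu}$ and let $\tau_\mu$ be the normalised left quantum trace on $\BB(V_\mu)$. This is a state which tends to $\tr$ as $q\to1$. With the coefficients $a_{m,\mu}$ of $\xi_m$, we define the Markov operators
\[
P_m(Z)=\sum_\mu a_{m,\mu}^2(\tau_\mu\ot\io)\big(u^{\mu*}(1\ot Z)u^\mu\big)
\]
and put $E_{m,q}=P_m(D_q)-D_q=\sum_\mu a_{m,\mu}^2(\tau_\mu\ot\io)(\nabla_{V_\mu}D_q)$. This operator is odd, selfadjoint and equivariant. By Lemma \ref{l:sharp}, its norm is bounded independently of $q$.

\begin{lemma}\label{l:average}
For every real $x\in\cO$ we have
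\[
\limsup_{m\to\infty}\ \limsup_{q\to1}\|[D_q+E_{m,q},x_q]\|\leq\Lip(x).
\]
\end{lemma}
\begin{proof}
Let $\mathcal N$ be the $C^*$-algebra of bounded families $(Z_q)_{q<1}$ in $\BB(H)$, modulo those tending to zero in norm as $q\to1$. The product and the involution on $\cO$ are continuous in $q$. So $x\mapsto(x_q)$ defines a $*$-homomorphism $\cO(G)\to\mathcal N$, which extends to $C(G)$. By Lemma \ref{l:sharp}, $\delta(x)=([D_q,x_q])$ defines a derivation $\cO(G)\to\mathcal N$ with $\|\delta(u^\mu)\|\leq|\mu|+C_0$. The maps $P_m$ descend to $\mathcal N$, where $\tau_\mu$ becomes $\tr$. The class of $(E_{m,q})$ is $E_m=\sum_\mu a_{m,\mu}^2(\tr\ot\io)(u^{\mu*}\delta(u^\mu))$. Since $\cO(G)$ is commutative, $[\delta(u^\mu),x]=-[u^\mu,\delta(x)]$, and hence
\[
\delta(x)+[E_m,x]=P_m(\delta(x)).
\]
We must therefore show that $\limsup_m\|P_m(\delta(x))\|\leq\Lip(x)$.

Put $\xi_{m,k}(g)=\xi_m(k^{-1}g)$. By the Schur orthogonality relations, $P_m(Z)=\int_G\xi_{m,k}Z\xi_{m,k}\,dk$ for $Z\in\mathcal N$. Thus $P_m$ is a completely contractive $C(G)$-bimodule map. For $y\in C(G)$, replacing $y$ by $y-y(k)$ under the integral and using the Cauchy--Schwarz inequality gives
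\[
\|[P_m(Z),y]\|\leq2\|Z\|\sup_{g\in G}\Big(\int_G\xi_m(k^{-1}g)^2|y(g)-y(k)|^2\,dk\Big)^{1/2}\longrightarrow0 .
\]
So $\bar\delta(x)=(P_m(\delta(x)))_m$ defines a derivation into $\ell^\infty(\mathcal N)/c_0(\mathcal N)$ whose values commute with $C(G)$, and $\|\bar\delta(u^\mu)\|\leq|\mu|+C_0$.

Let $\sigma$ be an irreducible representation of the $C^*$-algebra generated by $C(G)$ and the values of $\bar\delta$. The central subalgebra $C(G)$ acts by evaluation at some point $g$, and $\sigma\bar\delta$ is a point derivation at $g$. Hence $\sigma\bar\delta(x)=\sum_k(e_kx)(g)Z_k$ for certain operators $Z_k$. Taking $x$ to run over the entries of $u^\mu$, we see that $\|\sum_ke_k\ot Z_k\|\leq|\mu|+C_0$ when the first leg acts on $V_\mu$. Apply the vector state of a translate of the highest weight vector to the first leg. This gives $\|\sum_kv_kZ_k\|\leq|v|+C_0$ for every $v=\sum_kv_ke_k$ in the adjoint orbit corresponding to $\mu$. Replacing $\mu$ by large multiples removes $C_0$, and the positive multiples of these orbits are dense in $\g$. So $\|\sum_kv_kZ_k\|\leq|v|$ for all $v\in\g$. For real $x$ we conclude that $\|\sigma\bar\delta(x)\|\leq|dx(g)|\leq\Lip(x)$, and hence $\|\bar\delta(x)\|\leq\Lip(x)$.
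\end{proof}

The operator $D_q+E_{m,q}$ need not have the classical spectrum. The next lemma shows that $E_{m,q}$ almost anticommutes with $F_q$, so that it can be produced by a rotation.

\begin{lemma}\label{l:odd}
For each $m$ there is a constant $C$ such that, for all $q$ and $\la$,
\[
\|(F_qE_{m,q}+E_{m,q}F_q)_\la\|\leq C\big(|\log q|+N_\la^{-1}\big).
\]
\end{lemma}
\begin{proof}
Fix $\mu$, and put $V=V_\mu$ and $Z=\nabla_VD_q=\nabla_V(NF_q)$. Squaring the identity $(\hD_q\ot\io)(NF_q)=NF_q+Z$ gives
\[
N(F_qZ+ZF_q)=\nabla_V(N^2)-Z^2 .
\]
Since $Z$ is bounded uniformly in $q$, it suffices to bound the $\la$-component of $(\tau_\mu\ot\io)(\nabla_V(N^2))$ by a multiple of $1+|\log q|N_\la$. This component is the scalar
\[
\sum_\nu\mathsf p_q(\nu)(N_\nu^2-N_\la^2),\qquad\text{where}\quad\mathsf p_q(\nu)=[V\ot V_\la:V_\nu]\,\frac{\dim_qV_\nu}{\dim_qV\,\dim_qV_\la}.
\]
For $q=1$ it equals $N_\mu^2-|\rho|^2$, because $\bt$ has trace zero. Let $\theta(s)=\log(\sinh(s)/s)$, which is $1$-Lipschitz. By the quantum Weyl dimension formula,
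\[
\log\frac{\dim_qV_\nu}{\dim V_\nu}=\sum_{\alpha>0}\Big(\theta\big((\nu+\rho,\alpha)\log q\big)-\theta\big((\rho,\alpha)\log q\big)\Big).
\]
Only those $\nu$ with $|\nu-\la|\leq r_V$ occur in the sum over $\nu$. For these we get $\mathsf p_q(\nu)=\mathsf p_1(\nu)(1+O(|\log q|))$ and $N_\nu^2-N_\la^2=O(N_\la)$, uniformly in $\la$. This proves the lemma.
\end{proof}

\begin{prop}\label{p:background}
There are numbers $R(q)$ tending to infinity as $q\to1$, and bounded even selfadjoint equivariant operators $K_{0,q}$, such that $p_{R(q)}K_{0,q}=0$, $(\|K_{0,q}\|+\|K_{0,q}\|^2)/R(q)\to0$ and
\[
\limsup_{q\to1}\big\|\big[D_q+i[K_{0,q},F_q],x_q\big]\big\|\leq\Lip(x)\qquad\text{for all real }x\in\cO .
\]
\end{prop}
\begin{proof}
Fix $m$ and $R$, and write $E=E_{m,q}$. Let $\vartheta$ be the continuous function which is $0$ on $[0,R]$, affine on $[R,2R]$ and $\pi/2$ on $[2R,\infty)$. Put $\mathsf s=\sin\vartheta(N)$, $\mathsf c=\cos\vartheta(N)$ and $K=\frac i4\mathsf s^2[F_q,E]$. Then $K$ is even and selfadjoint, $p_RK=0$, and $\|K\|$ is bounded in terms of $m$ alone. By Lemma \ref{l:odd},
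\[
i[K,F_q]=\mathsf s^2E-\tfrac12\mathsf s^2F_q(F_qE+EF_q)=\mathsf s^2E+O\big(|\log q|+R^{-1}\big).
\]
Here and below the implied constants depend only on $m$ and on the real element $x$ under consideration. By \eqref{eq:nabla} and \eqref{eq:cutoff}, the commutators of $\mathsf s$ and $\mathsf c$ with $x_q$, $[D_q,x_q]$ and $[E,x_q]$ are $O(R^{-1})$. Hence
\[
[D_q+\mathsf s^2E,x_q]=\mathsf c\,[D_q,x_q]\,\mathsf c+\mathsf s\,[D_q+E,x_q]\,\mathsf s+O(R^{-1}).
\]
Since $\mathsf c^2+\mathsf s^2=1$ and $\mathsf c=p_{2R}\mathsf c$, the sum of the first two terms has norm at most the larger of $\|p_{2R}[D_q,x_q]p_{2R}\|$ and $\|[D_q+E,x_q]\|$. The former converges to $\|p_{2R}[D_1,x]p_{2R}\|\leq\Lip(x)$ as $q\to1$. By Lemma \ref{l:average}, we obtain
\[
\limsup_{m\to\infty}\ \limsup_{R\to\infty}\ \limsup_{q\to1}\big\|\big[D_q+i[K,F_q],x_q\big]\big\|\leq\Lip(x).
\]

Let $x^{(1)},x^{(2)},\dots$ be real elements which include a dense subset of the real part of each $\cO_m$. For each $j$, choose $m_j$, then $R_j\geq j$, and then $q_j\in(1-1/j,1)$ larger than $q_{j-1}$, with the following property. For all $q\in[q_j,1)$, the corresponding $K$ satisfies $(\|K\|+\|K\|^2)/R_j\leq1/j$, and the norm above is at most $\Lip(x)+1/j$ for $x\in\{x^{(1)},\dots,x^{(j)}\}$. Use these data for $q\in[q_j,q_{j+1})$, and put $K_{0,q}=0$ and $R(q)=1$ for $q<q_1$. The desired estimate then holds for every $x^{(j)}$. In particular, the seminorms in question are bounded on each $\cO_m$, uniformly for $q$ near $1$, so the estimate extends to all real $x$.
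\end{proof}

\subsection{Uniformity of the Berezin approximation}
With $R(q)$ as above, put $\ell_q=L_{D_q,R(q)}$. This seminorm sees only the part of the spectrum which we do not rotate.

\begin{lemma}\label{l:compact}
Let $q_n\to1$ and let $x_n\in C(G_{q_n})$ be selfadjoint, with $h(x_n)=0$ and $\ell_{q_n}(x_n)\leq1$. Along a subsequence, each Peter--Weyl component of $x_n$ converges to the corresponding component of a real function $x\in C(G)$ with $h(x)=0$ and $\Lip(x)\leq1$.
\end{lemma}
\begin{proof}
If $z_n\to z$ in some $\cO_m$, then $\liminf_n\ell_{q_n}(z_n)\geq L_{D_1,R}(z)$ for every $R$, and hence $\liminf_n\ell_{q_n}(z_n)\geq L_{D_1}(z)$. Now $L_{D_1}$ is a norm on $\cO_m\cap\ker h$. So every sequence $(z_n)$ in this space with $\ell_{q_n}(z_n)\leq1$ is bounded, as one sees by normalising. By Lemma \ref{l:slice}, this applies to $(\beta_m'x_n)_n$ for each $m$.

On a fixed Peter--Weyl component, $\beta_m'$ is close to the identity if $m$ is large and $q$ is then taken close to $1$. So each component of $x_n$ is bounded, and we may assume that they all converge. Then $\beta_m'x_n$ converges to a real function $z_m$ with $h(z_m)=0$ and $\Lip(z_m)\leq1$. By the Arzel\`a--Ascoli theorem, $(z_m)$ has a uniform cluster point $x$, and $x$ has the required components.
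\end{proof}

Let $\ep_k$ be the distance from $\chi_k$ to $\epsilon$ for $q=1$, so that $\ep_k\to0$. The state $\chi_k$ involves only finitely many Peter--Weyl components, on which it depends continuously on $q$. Lemma \ref{l:compact} therefore gives
\[
\limsup_{q\to1}d_{\ell_q}(\chi_k,\chi_j)\leq\ep_k+\ep_j\qquad\text{for all }k,j.
\]
We may thus choose integers $j(q)\geq1$, tending to infinity as $q\to1$, such that for $q$ close to $1$,
\begin{equation}\label{eq:bridge}
d_{\ell_q}(\chi_k,\chi_{j(q)})\leq\ep_k+\ep_{j(q)}+1/j(q)\qquad\text{for all }k\leq j(q).
\end{equation}
We now define $\wD_q=w_qD_qw_q^*$ to be an operator given by Proposition \ref{p:construct} for the data $K_{0,q}$, $R(q)$ and $\eta(q)=\kappa_{j(q)}^{1/4}$. For $q<1/2$ any data will do. We put $\wD_1=D_1$ and $L_q=L_{\wD_q}$. Since $p_{R(q)}w_q=p_{R(q)}$, we have $\ell_q\leq L_q$.

\begin{prop}\label{p:uniform}
For every real $x\in\cO$ and every $k$ we have
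\[
\limsup_{q\to1}L_q(x_q)\leq\Lip(x)\qquad\text{and}\qquad\limsup_{q\to1}d_{L_q}(\chi_k,\epsilon)\leq\ep_k .
\]
\end{prop}
\begin{proof}
The right hand side in Proposition \ref{p:construct}(1) tends to zero as $q\to1$. So the first claim follows from \eqref{eq:generator} and Proposition \ref{p:background}. By \eqref{eq:distance},
\[
d_{L_q}(\chi_{j(q)},\epsilon)\leq6c_q^{-1}\kappa_{j(q)}^{1/4}\longrightarrow0,
\]
since $c_q\to(\dim S)^{-3}$. As $d_{L_q}\leq d_{\ell_q}$, the second claim follows from \eqref{eq:bridge} and the triangle inequality.
\end{proof}

\subsection{Convergence to $G$}
We can now prove Theorem \ref{t:B}.

\begin{theorem}\label{t:limit}
As $q\to1$, the metric spectral triples $(C(G_q),H,\wD_q)$ converge to $(C(G),H,D_1)$ in the spectral propinquity, and $(C(G_q),L_q)$ converges to $(C(G),\Lip)$ in the quantum propinquity.
\end{theorem}
\begin{proof}
The unitaries $v_q=w_q\cF_q$ satisfy $\wD_q=v_qD_1v_q^*$ and tend strongly to $1$. We apply Proposition \ref{p:criterion} to $D=D_1$ and $A_q=v_q^*C(G_q)v_q$, with the Haar states. We identify $\cB_q$ with the set of selfadjoint $x\in C(G_q)$ such that $L_q(x)\leq1$ and $h(x)=0$.

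Let $\ep>0$. By Lemma \ref{l:slice}, the real elements $z\in\cO$ with $h(z)=0$ and $\Lip(z)<1$ are dense in the compact set $\cB_1$. Choose a finite set $\mathcal Z$ of such elements which is $\ep/2$-dense in $\cB_1$, and consider the families $(\operatorname{Re}z_q)_q$ for $z\in\mathcal Z$. They are continuous sections of the field, and $v_q^*(\operatorname{Re}z_q)v_q\to z$ strongly. Hence condition (2) of Proposition \ref{p:criterion} holds. By Proposition \ref{p:uniform}, we have $\operatorname{Re}z_q\in\cB_q$ for $q$ close to $1$.

Suppose that condition (1) fails. Then there are $q_n\to1$ and $x_n\in\cB_{q_n}$ with $\|x_n-z_{q_n}\|\geq\|x_n-\operatorname{Re}z_{q_n}\|\geq\ep$ for all $z\in\mathcal Z$. Pass to a subsequence with limit $x\in\cB_1$ as in Lemma \ref{l:compact}, and pick $z\in\mathcal Z$ with $\|x-z\|\leq\ep/2$. For each $k$ we have $\beta_kx_n\to\beta_kx$ in $\cO_{2k}$. By Lemma \ref{l:slice}, Proposition \ref{p:uniform} and the continuity of the field,
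\[
\limsup_n\|x_n-z_{q_n}\|\leq\limsup_n\|x_n-\beta_kx_n\|+\|\beta_kx-z\|\leq2\ep_k+\ep/2 .
\]
For large $k$ this is a contradiction. So Proposition \ref{p:criterion} applies, and the theorem is proved.
\end{proof}

\begin{thebibliography}{DLSSV05}

\bibitem[AgK18]{AgKa} K. Aguilar and J. Kaad, \emph{The Podle\'s sphere as a spectral metric space}, J. Geom. Phys. \textbf{133} (2018), 260--278.

\bibitem[AKK22]{AKK} K. Aguilar, J. Kaad and D. Kyed, \emph{The Podle\'s spheres converge to the sphere}, Comm. Math. Phys. \textbf{392} (2022), 1029--1061.

\bibitem[AuK25]{AuKy} A. Austad and D. Kyed, \emph{Quantum metrics from length functions on quantum groups}, arXiv:2503.01501.

\bibitem[BVZ15]{BVZ} J. Bhowmick, C. Voigt and J. Zacharias, \emph{Compact quantum metric spaces from quantum groups of rapid decay}, J. Noncommut. Geom. \textbf{9} (2015), 1175--1200.

\bibitem[Cha02]{Cha} P. S. Chakraborty, \emph{From $C^*$-algebra extensions to CQMS, $SU_q(2)$, Podle\'s sphere and other examples}, arXiv:math/0210155.

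\bibitem[CP03]{CP} P. S. Chakraborty and A. Pal, \emph{Equivariant spectral triples on the quantum $SU(2)$ group}, $K$-Theory \textbf{28} (2003), 107--126.

\bibitem[CI06]{CI} E. Christensen and C. Ivan, \emph{Spectral triples for AF $C^*$-algebras and metrics on the Cantor set}, J. Operator Theory \textbf{56} (2006), 17--46.

\bibitem[Con94]{Con94} A. Connes, \emph{Noncommutative geometry}, Academic Press, 1994.

\bibitem[DLSSV05]{DLSSV} L. D\c{a}browski, G. Landi, A. Sitarz, W. van Suijlekom and J. C. V\'arilly, \emph{The Dirac operator on $SU_q(2)$}, Comm. Math. Phys. \textbf{259} (2005), 729--759.

\bibitem[HZ17]{HZ} A. Hawkins and J. Zacharias, \emph{Spectral metric spaces on extensions of $C^*$-algebras}, Comm. Math. Phys. \textbf{350} (2017), 475--506.

\bibitem[Izu02]{Izu} M. Izumi, \emph{Non-commutative Poisson boundaries and compact quantum group actions}, Adv. Math. \textbf{169} (2002), 1--57.

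\bibitem[INT06]{INT} M. Izumi, S. Neshveyev and L. Tuset, \emph{Poisson boundary of the dual of $SU_q(n)$}, Comm. Math. Phys. \textbf{262} (2006), 505--531.

\bibitem[Kaa24]{Kaa} J. Kaad, \emph{Noncommutative metric geometry of quantum circle bundles}, arXiv:2410.03475.

\bibitem[KK25]{KK} J. Kaad and D. Kyed, \emph{The quantum metric structure of quantum $SU(2)$}, Mem. Eur. Math. Soc. \textbf{18} (2025); arXiv:2205.06043.

\bibitem[Kos99]{Kos} B. Kostant, \emph{A cubic Dirac operator and the emergence of Euler number multiplets of representations for equal rank subgroups}, Duke Math. J. \textbf{100} (1999), 447--501.

\bibitem[Lat13]{Lat15} F. Latr\'emoli\`ere, \emph{Convergence of fuzzy tori and quantum tori for the quantum Gromov--Hausdorff propinquity: an explicit approach}, arXiv:1312.0069.

\bibitem[Lat16]{Lat16} F. Latr\'emoli\`ere, \emph{The quantum Gromov--Hausdorff propinquity}, Trans. Amer. Math. Soc. \textbf{368} (2016), 365--411.

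\bibitem[Lat22]{Lat22} F. Latr\'emoli\`ere, \emph{The Gromov--Hausdorff propinquity for metric spectral triples}, Adv. Math. \textbf{404} (2022), Paper No. 108393.

\bibitem[Lat26]{Lat26} F. Latr\'emoli\`ere, \emph{Continuity of almost commutative manifolds for the spectral propinquity}, arXiv:2603.19128.

\bibitem[Li09]{Li} H. Li, \emph{Compact quantum metric spaces and ergodic actions of compact quantum groups}, J. Funct. Anal. \textbf{256} (2009), 3368--3408.

\bibitem[MK24]{MiKa} M. H. Mikkelsen and J. Kaad, \emph{Spectral metrics on quantum projective spaces}, J. Funct. Anal. (2024), Paper No. 110466; arXiv:2310.04052.

\bibitem[NT10]{NT10} S. Neshveyev and L. Tuset, \emph{The Dirac operator on compact quantum groups}, J. Reine Angew. Math. \textbf{641} (2010), 1--20.

\bibitem[NT11]{NT11} S. Neshveyev and L. Tuset, \emph{$K$-homology class of the Dirac operator on a compact quantum group}, Doc. Math. \textbf{16} (2011), 767--780; arXiv:1102.0248.

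\bibitem[NT12]{NT12} S. Neshveyev and L. Tuset, \emph{Quantized algebras of functions on homogeneous spaces with Poisson stabilizers}, Comm. Math. Phys. \textbf{312} (2012), 223--250; arXiv:1103.4346.

\bibitem[NT13]{NT13} S. Neshveyev and L. Tuset, \emph{Compact quantum groups and their representation categories}, Cours Sp\'ecialis\'es 20, Soc. Math. France, 2013.

\bibitem[Rie98]{Rie98} M. A. Rieffel, \emph{Metrics on states from actions of compact groups}, Doc. Math. \textbf{3} (1998), 215--229.

\bibitem[Rie04]{Rie04} M. A. Rieffel, \emph{Gromov--Hausdorff distance for quantum metric spaces}, Mem. Amer. Math. Soc. \textbf{168} (2004), no. 796, 1--65.

\bibitem[Soi91]{Soi} Ya. S. Soibelman, \emph{Algebra of functions on a compact quantum group and its representations}, Leningrad Math. J. \textbf{2} (1991), 161--178.

\bibitem[SD99]{SD} J. V. Stokman and M. S. Dijkhuizen, \emph{Quantized flag manifolds and irreducible $*$-representations}, Comm. Math. Phys. \textbf{203} (1999), 297--324.

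\bibitem[Tom07]{Tom} R. Tomatsu, \emph{A characterization of right coideals of quotient type and its application to classification of Poisson boundaries}, Comm. Math. Phys. \textbf{275} (2007), 271--296.

\bibitem[Wor98]{Wor} S. L. Woronowicz, \emph{Compact quantum groups}, Sym\'etries quantiques (Les Houches, 1995), North-Holland, 1998, 845--884.

\end{thebibliography}

\end{document}
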